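\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title[Hodge--Riemann relations for complex groups]
{Hodge--Riemann relations for representations of complex reductive groups}
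\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Schmid--Vilonen conjecture for complex reductive groups at
rational infinitesimal character. On every irreducible Harish-Chandra module,
the Hermitian form invariant under the compact real form is definite, with
alternating signs, on the successive orthogonal complements of the Hodge
filtration. We also compute the Hodge filtration by an elementary formula that
involves only the long intertwining operator. The proof extends the local
Lefschetz calculation governing Jantzen filtrations to torus actions with
weights of both signs, and applies it to slices in the affine Grassmannian of
the dual group.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group, $T\subset B$ a maximal torus
and a Borel subgroup, $R\supset R^+$ the roots and positive roots, and $W$ the
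Weyl group. Let $U$ be a maximal compact subgroup such that $U\cap T$ is a
maximal torus of $U$. We regard $G$ as a real group. Its Harish-Chandra modules
are $(\g_\C,K)$-modules, where $\g_\C=\g\oplus\g$ and $K\simeq G$ is the
complexification of $U$. For such a module $M$ and an irreducible
representation $V$ of $K$, put $M_V=\Hom_K(V,M)$. For $\xi\in\mathfrak t^*$ and
$\beta\in R$, put $\xi_\beta=\langle\xi,\beta^\vee\rangle$.

For $\mu\in X^*(T)$ and $\nu\in\mathfrak t^*$, let $I(\mu,\nu)$ and
$\bar I(\mu,\nu)$ be the principal series induced from $B$ and from the
opposite Borel subgroup. The parameter $\nu$ is scaled so that the
infinitesimal character is $\bigl(\frac12(\mu+\nu),\frac12(\mu-\nu)\bigr)$.
Both modules are realized on the same space of functions on $U$. Their
multiplicity space for $V$ is the dual of the weight space $V_\mu$, which we
identify with $V_\mu$ by a contravariant form. The \emph{minimal $K$-type} has
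extremal weight $\mu$ and occurs once. The constituent containing it is denoted
$J(\mu,\nu)$. These constituents exhaust the irreducible modules, and they
depend only on the $W$-orbit of $(\mu,\nu)$ \cite{Zh,Du}. Every irreducible
module with rational infinitesimal character is therefore of the form
$J=J(\mu,\nu)$ with
\begin{equation}\label{eq:param}
 \nu\in X^*(T)\otimes\Q,\qquad \mu+\nu\ \text{dominant}.
\end{equation}

The module $J$ carries two canonical structures. The first is the
\emph{$c$-form} $\langle\ ,\ \rangle$, the Hermitian form that is invariant
under the compact real form of $\g_\C$ \cite{ALTV}. We normalize it to be
positive on the minimal $K$-type. The unitarity of $J$ can be read off from
this form. The second is the \emph{Hodge filtration} $F_\bullet J$. At the
dominant twist, $J$ is the space of global sections of a unique irreducible
twisted $\mathcal D$-module on the flag variety of $\g_\C$. That
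$\mathcal D$-module underlies a pure Hodge module, and $F_pJ$ is the space of
global sections of the $p$-th step of Saito's filtration \cite{SV,DV1}. We
index the filtration so that the minimal $K$-type first appears in $F_0J$.
Schmid and Vilonen conjectured, for every real reductive group, that these two
structures are related by Hodge--Riemann sign rules \cite{SV}.

To state the result, put
\[
 D_\beta=\{|\mu_\beta|+2,\ |\mu_\beta|+4,\ \ldots\}\qquad(\beta\in R).
\]
Decompose $V$ under the $\mathfrak{sl}_2$ attached to $\beta$. Let
$A_\beta(t)$ be the operator on $V_\mu$ that acts on the isotypic part of
highest weight $n$ by the scalar
\[
 \prod_{j\in D_\beta,\ j\le n}\frac{t-j}{t+j}.
\]
For a convex order $\beta_1,\dots,\beta_r$ of $R^+$, set
\begin{equation}\label{eq:A}
 A(\xi)=A_{\beta_r}(\xi_{\beta_r})\cdots A_{\beta_1}(\xi_{\beta_1}).
\end{equation}
This product is independent of the convex order. It is the matrix on $V_\mu$ of
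the long intertwining operator $I(\mu,\xi)\to\bar I(\mu,\xi)$, normalized to be
the identity on the minimal $K$-type \cite{Zh,Du}. Condition \eqref{eq:param}
gives
\begin{equation}\label{eq:lower}
 \nu_\beta\ge-|\mu_\beta|\qquad(\beta\in R^+).
\end{equation}
Hence $A$ is regular at $\nu$. Its image is $J$, and the $c$-form on
$J_V=V_\mu/\ker A(\nu)$ is
\begin{equation}\label{eq:cform}
 \langle u,v\rangle=(A(\nu)u\mid v),
\end{equation}
where $(\ \mid\ )$ is the $U$-invariant inner product.

\begin{maintheorem}
Let $J=J(\mu,\nu)$ be an irreducible Harish-Chandra module for a complex
reductive group, with $(\mu,\nu)$ as in \eqref{eq:param}.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item The $c$-form is nondegenerate on every $F_pJ$, and
\[
 (-1)^p\langle v,v\rangle>0
 \qquad\text{for }0\ne v\in F_pJ\cap(F_{p-1}J)^\perp .
\]
\item Let $\varphi$ be any strictly dominant rational weight, and regard $J_V$
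as the image of $A(\nu)$ in $V_\mu$. Then
\[
 F_pJ_V=\bigl\{u(0):\ u\in V_\mu[s],\ \deg u\le p,\
 A(\nu+s\varphi)^{-1}u(s)\text{ has no pole on }[0,\infty)\bigr\}.
\]
\end{enumerate}
\end{maintheorem}

The theorem is proved in Section~\ref{sec:proof}. Part (a) is the
Schmid--Vilonen conjecture for these modules. It says that $J$, whether unitary
or not, is a polarized Hodge structure of infinite rank. Part (b) reduces
Saito's filtration to linear algebra in the finite-dimensional representations
of $G$. Real groups that are not complex, and irrational infinitesimal
characters, are not covered; see Section~\ref{sec:scope}.

\subsection*{The geometric comparison}

The argument compares three vector bundles on the projective line with
coordinate $s$. Each has generic fibre $V_\mu\otimes\C(s)$.

The first is algebraic. Its local sections are those of the family
$I(\mu,\nu+s\varphi)$ along the ray $[0,\infty)$, and those of
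$\bar I(\mu,\nu+s\varphi)$ at all other points. Filtering its global
meromorphic sections by their order at infinity produces the right-hand side
of (b).

The second comes from the dual group. It is the equivariant intersection
cohomology of a slice in the affine Grassmannian, with supports in the
attracting set of the cocharacter determined by $\nu$. Its intersection form is
essentially \eqref{eq:cform}. This cocharacter has weights of both signs, so
the slice is not a cone for it. We replace the projectivized cone by a
geometric invariant theory quotient. The relative Hodge--Riemann relations for
that quotient give the signs in (a).

The third is obtained from Hodge modules on the flag variety by means of the
Kashiwara--Malgrange filtration. We show that it contains the first bundle and
has the same degree. The two are therefore equal.

\subsection*{Relation with earlier work}

The starting point is Ciubotaru's proof of the Jantzen conjecture for graded
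affine Hecke algebras \cite{Ci}. There an intertwining operator is identified
with a costalk-to-stalk map on a contracting slice, and hard Lefschetz on the
projectivized slice determines its elementary divisors. Jantzen filtrations are
studied largely because they control the signs of invariant forms
\cite{BC,ALTV}. Here the dual-group method is carried to the complex place and
made to determine those signs. The calculation for a contracting cone goes back
to Bernstein and Lunts \cite{BL} and, as explained in \cite{Ci}, to Grojnowski.
Its signed version is Williamson's local Hodge theory \cite{Wi}. Fujita and
Hernandez use a hard Lefschetz property of hyperbolic localization in a quiver
setting \cite{FH}. Proposition~\ref{prop:HR} is a statement of the same kind,
with signs.

The strongest previous results on the conjecture are due to Davis and Vilonen.
They proved that the $c$-form is positive on the lowest Hodge piece \cite{DV1}
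and that the conjecture holds for tempered modules \cite{DV2}. They also proved
that the signature on each $K$-type is the value predicted by the conjecture,
and deduced their unitarity criterion \cite{DV3}. Equality of signatures does
not imply that the form is nondegenerate on $F_pJ$, and it does not locate the
positive and negative subspaces. The conjecture itself was known for
$\mathrm{SL}_2(\R)$ and for some further special classes of modules; see the
discussion in \cite{DV3}. To our knowledge it had not been proved for all
rational parameters of any simple group of higher rank.

We use the vanishing theorem of \cite{DV3}, and our degree count follows the
wall-crossing method of that paper. The description of Hodge filtrations in
families comes from \cite{Sa2,MP,DV3,DY}. The relation between the operators
\eqref{eq:A} and the affine Grassmannian is due to Braverman and Finkelberg
\cite{BF}; see also Ginzburg and Riche \cite{GR}.

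\subsection*{Conventions and organization}

A module with the $K$-types of $I(\mu,\nu)$ is called \emph{cyclic} if its
minimal $K$-type generates it. It is called \emph{cocyclic} if every nonzero
submodule contains the minimal $K$-type. Intersection complexes are placed in
topological degrees, so that they restrict to the constant sheaf in degree zero
on the smooth locus. Throughout, $(\mu,\nu)$ satisfies \eqref{eq:param},
$\varphi\in2X^*(T)$ is strictly dominant, and
\[
 \nu(s)=\nu+s\varphi .
\]
Rescaling $\varphi$ by a positive number does not affect part (b).

Section~\ref{sec:lattices} constructs the algebraic bundle.
Section~\ref{sec:local} proves the local Hodge--Riemann relations, and
Section~\ref{sec:slice} applies them to the affine Grassmannian.
Section~\ref{sec:hodge} identifies Saito's filtration and proves the main
theorem. Section~\ref{sec:scope} discusses the hypotheses.
Appendix~\ref{app:models} works out examples in ranks one and two.

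\section{Lattices and filtrations}\label{sec:lattices}

\subsection{Bundles on the projective line}

Let $\cE$ be a vector bundle on $\PP^1$. Its fibre at a finite point is
filtered by the images of the spaces $H^0(\cE(p\cdot\infty))$. If
$\cE\simeq\bigoplus_i\cO(-p_i)$, this filtration jumps at the integers $p_i$.
Put
\[
 h(\cE)=\sum_ip_i=-\deg\cE .
\]
If $\cE\subset\cE'$ have the same generic fibre, then $h(\cE)-h(\cE')$ is the
length of $\cE'/\cE$.

The graded module $\bigoplus_pH^0(\cE(p\cdot\infty))$ is free over
$\C[\sigma,\hbar]$. Here $\hbar$ acts by inclusion, and $\sigma=s\hbar$.
Conversely, every finite free graded $\C[\sigma,\hbar]$-module arises in this
way from a vector bundle.

\subsection{Lattices in the generic principal series}

We use the cyclicity theorem for complex groups \cite{Zh,Du}:
\begin{enumerate}[label=\textup{(P)},leftmargin=2.8em]
\item If $\xi_\beta\notin-D_\beta$ for all $\beta\in R^+$, then $I(\mu,\xi)$ is
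cyclic and $\bar I(\mu,\xi)$ is cocyclic. If $\xi_\beta\notin D_\beta$ for all
$\beta\in R^+$, then $\bar I(\mu,\xi)$ is cyclic and $I(\mu,\xi)$ is cocyclic.
\end{enumerate}

Let $\mathbf I$ be the module $\bar I(\mu,\nu(s))$ over the field $\C(s)$. Thus
$\mathbf I_V=V_\mu\otimes\C(s)$. For $x\in\PP^1$, let $\cO_x\subset\C(s)$ be
the local ring. A \emph{normalized lattice at $x$} is a $K$-stable
$\cO_x$-submodule $L\subset\mathbf I$ with the following properties.
\begin{itemize}[leftmargin=2em]
\item Each $L_V$ is a finitely generated $\cO_x$-module spanning $\mathbf I_V$.
\item For the minimal $K$-type, $L_V=V_\mu\otimes\cO_x$.
\item $L$ is stable under $\g_\C$ if $x$ is finite, and under $s^{-1}\g_\C$ if
$x=\infty$.
\end{itemize}

The spaces $V_\mu\otimes\cO_x$ form a normalized lattice $\bar L_x$. For finite
$x$ its fibre is $\bar I(\mu,\nu(x))$. For real $x\ge0$, the operator
$A(\nu(s))$ is regular at $x$ by \eqref{eq:lower}. Hence
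\[
 L_x=A(\nu(s))\bar L_x
\]
is a second normalized lattice, with fibre $I(\mu,\nu(x))$. By (P), for $x\ge0$
the fibre of $L_x$ is cyclic and that of $\bar L_x$ is cocyclic.

\begin{lemma}[Extremal lattices]\label{lem:extremal}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.4em]
\item A normalized lattice with cyclic fibre is contained in every normalized
lattice at the same point.
\item At a finite point, a normalized lattice with cocyclic fibre contains
every normalized lattice.
\item The fibre of $\bar L_\infty$ is cyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Nakayama's lemma, applied in each isotypic component, such a lattice is
generated by its minimal $K$-type.

(2) Let $L$ have cocyclic fibre, and let $L'$ be another normalized lattice.
The fibre of $L'$ is admissible and has an infinitesimal character, so it is
finitely generated. By Nakayama's lemma again, so is $L'$. Choose $k\ge0$
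minimal with $(s-x)^kL'\subset L$. If $k>0$, the image of $(s-x)^kL'$ in the
fibre of $L$ is a nonzero submodule that misses the minimal $K$-type. This is
impossible, so $k=0$.

(3) The fibre at infinity is the space of $K$-finite sections of a line bundle
on $U/(U\cap T)$. Equivalently, it is the space of algebraic sections of a line
bundle on $G/T$. In the compact picture, $s^{-1}\g_\C$ acts on this fibre by
multiplication by the linear functions on the coadjoint orbit of $\varphi$.
This orbit is closed and isomorphic to $G/T$, so the linear functions generate
its coordinate ring. The sections in a nonzero $G$-stable subspace have no
common zero, and they therefore generate the module.
\end{proof}

\subsection{The algebraic bundle}

Define a vector bundle $\cE_V$ on $\PP^1$, with generic fibre $\mathbf I_V$, by
prescribing its stalks:
\begin{equation}\label{eq:E}
 \cE_{V,x}=
 \begin{cases}
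  (L_x)_V,&x\in[0,\infty),\\
  (\bar L_x)_V,&x\in\PP^1\setminus[0,\infty).
 \end{cases}
\end{equation}
The two choices differ at only finitely many points. Moreover
\begin{equation}\label{eq:hE}
 h(\cE_V)=\sum_{x\ge0}\ord_{s=x}\det A(\nu(s)).
\end{equation}
The fibre of $\cE_V$ at $0$ is $I(\mu,\nu)_V$. Denote its filtration by
$F'_\bullet$, and use the same symbol for the image filtration on the quotient
$J_V$.

A section of $\cE_V(p\cdot\infty)$ is a polynomial $u\in V_\mu[s]$ of degree at
most $p$ such that $A(\nu(s))^{-1}u(s)$ has no pole on $[0,\infty)$. Hence
$F'_pJ_V$ is the right-hand side of part (b) of the Main Theorem. It remains to
prove that $F'$ satisfies the sign rule, and that $F'=F$.

\section{Local Hodge--Riemann theory}\label{sec:local}

\subsection{Cohomology with linear supports}

Let a torus $\TT$ act linearly on a vector space $E$. Let $Y\subset E$ be an
irreducible, closed, stable subvariety of dimension $d$ that contains $0$. Put
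$\mathsf S=H^*_\TT(\mathrm{pt},\R)$. For a stable subspace $E'\subset E$, write
\[
 N(E')=IH^*_{\TT,\,Y\cap E'}(Y,\R)
\]
for equivariant intersection cohomology with supports in $Y\cap E'$. The
localization theorem \cite{GKM} gives the following.
\begin{enumerate}[label=\textup{(L)},leftmargin=2.8em]
\item For $E'\subset E''$, the map $N(E')\to N(E'')$ is an isomorphism near
every point of $\operatorname{Lie}\TT$ at which no weight of $E''/E'$ vanishes.
\end{enumerate}

The self-duality of the intersection complex gives a product from
$N(E')\otimes N(E'')$ to the equivariant Borel--Moore homology of
$E'\cap E''$. That homology is free of rank one over $\mathsf S$ on the
fundamental class. Suppose that $E'\cap E''$ has no zero weight. If the product
of $u$ and $v$ is $\phi\,[E'\cap E'']$, put
\[
 \int uv=\frac{\phi}{e(E'\cap E'')}\in\operatorname{Frac}\mathsf S,
\]
where $e$ is the equivariant Euler class. This pairing is unchanged when the
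supports are enlarged. It is symmetric on classes of even degree, and it lowers
degree by $2d$.

\subsection{Weights of both signs}

Now let $\TT=\C^\times$ and $\mathsf S=\R[z]$, where $z$ is the Euler class of
the weight-one line. Let $E^>$ be the sum of the weight spaces of strictly
positive weight. Negative weights and zero weights are allowed in $E$. Put
$N=N(E^>)$.

Setting $z=1$ in $\int uv$ gives a symmetric form $(\ ,\ )$ on $N/(z-1)N$. Let
$\mathsf J$ be the quotient by its radical, and let $\mathsf F_a\mathsf J$ be
the image of $N^{2a}$. Multiplication by $z$ shows that this filtration is
increasing.

\begin{proposition}[Local Hodge--Riemann relations]\label{prop:HR}
Assume that $N(0)$ and $N$ are finite free over $\R[z]$, that $N$ vanishes in
odd degrees, and that $N^{2a}$ has Hodge type $(a,a)$. Then $(\ ,\ )$ is
nondegenerate on every $\mathsf F_a\mathsf J$, and $(-1)^a(\ ,\ )$ is positive
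definite on $\mathsf F_a\mathsf J\cap(\mathsf F_{a-1}\mathsf J)^\perp$.
\end{proposition}

\begin{proof}
\step{Stabilization.}
For $n\ge1$, put $E_n=E\times\C^n$ and $Y_n=Y\times\C^n$, with weight one on
$\C^n$. By the K\"unneth formula this does not change $N$, and it shifts
$N(0)$. It multiplies the pairing by $z^{-n}$. Put $m=d+n-1$. For $u\in N^{2a}$
and $v\in N^{2b}$, homogeneity gives
\begin{equation}\label{eq:homog}
 \int_{Y_n}uv=(u,v)\,z^{a+b-m-1}.
\end{equation}

\step{The quotient.}
Let $Y_n^{\rm ss}$ be the set of points whose component in $E_n^>$ is nonzero.
The action on this set has finite stabilizers. Its quotient $Z$ has dimension
$m$, and
\[
 q:Z\longrightarrow Y_n/\!/\C^\times
\]
is projective. The class $z$ is a positive rational multiple of a relatively
ample class. The fibre of $q$ over the image $o$ of the origin is
\[
 P=\bigl((Y_n\cap E_n^>)\setminus\{0\}\bigr)/\C^\times .
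\]
Since stabilizers are finite, the equivariant intersection cohomology of
$Y_n^{\rm ss}$ is the intersection cohomology of $Z$, and the same holds with
supports. Excision therefore gives a long exact sequence
\[
 \cdots\longrightarrow N(0)\longrightarrow N\longrightarrow IH^*_P(Z)
 \longrightarrow\cdots ,
\]
where $N(0)$ now refers to $Y_n$. The third term is finite-dimensional, and the
first is torsion-free. Hence the first map is injective, and
$N\to IH^*_P(Z)$ is surjective. It is a morphism of mixed Hodge structures.

\step{The intersection form.}
Write the product of $u$ and $v$ as $\phi(z)[E_n^>]$. The intersection number
of their images in $Z$ is the integral of $\phi(z)$ over the weighted
projective space of $E_n^>$. This integral is the residue of $\phi(z)/e(E_n^>)$
at $z=0$. By \eqref{eq:homog},
\begin{equation}\label{eq:residue}
 \int_Zuv=(u,v)\qquad(u\in N^{2a},\ v\in N^{2b},\ a+b=m).
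\end{equation}

\step{The relative Hodge--Riemann relations.}
Apply the decomposition theorem to the direct image of the intersection complex
under $q$. The intersection form on $IH^*_P(Z)$ vanishes on the summands whose
support is larger than $\{o\}$. It is perfect on the sum $\mathsf K$ of the
summands supported at $o$. Thus $\mathsf K$ is the quotient of $IH^*_P(Z)$ by
the radical of its intersection form; compare \cite{dCM}. The space
$\mathsf K^{2a}$ has type $(a,a)$.

Saito's relative hard Lefschetz and polarization theorem
\cite[Th\'eor\`eme~5.3.1]{Sa1} now says the following for $2a\le m$. The form
\begin{equation}\label{eq:lefform}
 (u,v)\longmapsto\int_Zz^{m-2a}uv
\end{equation}
is nondegenerate on $\mathsf K^{2a}$, and it is definite of sign $(-1)^a$ on
the kernel of $z^{m-2a+1}$.

\step{Return to $\mathsf J$.}
Fix $a$. Take $n$ so large that $2a\le m$ and that $N^{2(m-a)}$ surjects onto
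$N/(z-1)N$. By \eqref{eq:residue}, a class in $N^{2a}$ then vanishes in
$\mathsf K$ exactly when it vanishes in $\mathsf J$. Hence
$\mathsf K^{2a}=\mathsf F_a\mathsf J$, and \eqref{eq:lefform} is the form
$(\ ,\ )$. Finally, $z^{m-2a+1}u$ vanishes in $\mathsf K$ exactly when it pairs
trivially with $N^{2a-2}$. By \eqref{eq:residue}, this means that $u$ is
orthogonal to $\mathsf F_{a-1}\mathsf J$.
\end{proof}

\section{The slice comparison}\label{sec:slice}

\subsection{The slice and its weights}

Fix an irreducible $V$ with $V_\mu\ne0$. Let $\check G\supset\check T$ be the
dual group and its maximal torus, so that
$\operatorname{Lie}\check T=\mathfrak t^*$. The geometric Satake equivalence
attaches to $V$ a Schubert variety in the affine Grassmannian of $\check G$
\cite{MV}. Let $Y$ be the standard transversal slice in this variety at the
fixed point $t^\mu$. It is the intersection with the orbit of $t^\mu$ under the
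kernel of $\check G[t^{-1}]\to\check G$.

The slice is an irreducible affine variety of even dimension $d$. It is stable
under $\TT=\check T\times\C^\times$, and loop rotation contracts it to $t^\mu$.
It therefore embeds equivariantly in its Zariski tangent space $E$ at that
point.

The real weights of $E$ occur among those of the root spaces
$\check\g_{\beta^\vee}t^k$ with $k<\min(0,\mu_\beta)$. Give
$\operatorname{Lie}\TT$ the coordinates $(\xi,\hbar)$ in which the
$\check T$-component is $\xi-\hbar\mu$ and loop rotation has speed $2\hbar$.
Every weight of $E$ then has one of the forms
\begin{equation}\label{eq:weights}
 \xi_\beta-j\hbar\quad(\beta\in R,\ j\in D_\beta),
 \qquad\qquad -2k\hbar\quad(k\ge1).
\end{equation}
Let $E^+$ and $E^-$ be the sums of the weight spaces of the first kind with
$\beta\in R^+$ and with $\beta\in-R^+$, respectively. The intersections
$Y\cap E^\pm$ are the intersections of the slice with the two opposite
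semi-infinite orbits through $t^\mu$.

\begin{theorem}[Mirkovi\'c--Vilonen, Braverman--Finkelberg]\label{thm:BF}
The modules $N(E^\pm)$ are free over $\mathsf S$. They are generated in degree
$d$ by classes of type $(d/2,d/2)$. After extending scalars to $\C$, there are
identifications $N(E^\pm)\simeq V_\mu\otimes\mathsf S$ under which the generic
isomorphism
\[
 N(E^-)\longleftarrow N(0)\longrightarrow N(E^+)
\]
from the left-hand module to the right-hand module is $A(\xi/\hbar)$.
\end{theorem}

The first two assertions are in \cite{MV}. The last is the main theorem of
\cite{BF}; see also \cite{GR}. It is stated there in terms of the dynamical Weyl
group operator of \cite{EV} for the longest element of $W$. That operator is
the product of \eqref{eq:A} and a constant lift of the longest element, up to
an affine change of variable. We have absorbed the constant in the
identification of $N(E^-)$, and the change of variable in the coordinates
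$(\xi,\hbar)$. Appendix~\ref{app:models} checks this normalization in rank one.

\subsection{Identification of the bundle}

A positive multiple of $(\nu,1)$ is a cocharacter of $\TT$. Let $E^>$ be the
sum of the weight spaces on which it is strictly positive. By
\eqref{eq:lower} and \eqref{eq:weights}, the weights that are nonnegative at
$(\nu,1)$ all have the form $\xi_\beta-j\hbar$ with $\beta\in R^+$. In
particular,
\[
 E^>\subset E^+ .
\]

For small $\varepsilon>0$, no weight vanishes at $(\nu-\varepsilon\varphi,1)$,
and $E^>$ is the attracting space of this element. By Braden's theorem
\cite{Br}, the nonequivariant intersection cohomology with supports in
$Y\cap E^>$ is pure. The equivariant spectral sequence therefore degenerates.
Thus $N(E^>)$ is free over $\mathsf S$, and its formation commutes with
restriction to subtori. The same holds for $N(0)$, by applying the argument to
loop rotation.

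By (L) and freeness, $N(E^>)$ embeds in $N(E^+)$. Its part of degree $2a$
therefore has type $(a,a)$, and it vanishes in odd degrees. So the hypotheses
of Proposition~\ref{prop:HR} hold for the cocharacter determined by $(\nu,1)$.

Restrict to the subtorus with Lie algebra
$\{(\hbar\nu+\sigma\varphi,\hbar)\}$, and put $s=\sigma/\hbar$. Give a class of
cohomological degree $d+2p$ the degree $p$. Then $N(E^>)\otimes\C$ is a free
graded $\C[\sigma,\hbar]$-module, and it defines a vector bundle on $\PP^1$.

\begin{proposition}\label{prop:geometric-bundle}
Under the embedding $N(E^>)\subset N(E^+)=V_\mu\otimes\mathsf S$, this bundle
is $\cE_V$. Consequently the filtration $F'$ on $I(\mu,\nu)_V$ does not depend
on $\varphi$.
\end{proposition}

\begin{proof}
On the line, a weight of $E^+/E^>$ is $\nu_\beta+s\varphi_\beta-j$, with
$\varphi_\beta>0$ and $\nu_\beta\le j$. It vanishes only at a point of
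$[0,\infty)$. By (L), the bundle agrees with $N(E^+)$ at all other points of
$\PP^1$, including infinity. Its stalks there are those of $\bar L_x$.

At a point $x\in[0,\infty)$, every weight of $E^>$ is positive and every weight
of $E^-$ is negative. By (L), the modules $N(E^>)$, $N(0)$ and $N(E^-)$ agree
near $x$. By Theorem~\ref{thm:BF}, their common stalk is
$A(\nu(s))(V_\mu\otimes\cO_x)$. These are the stalks prescribed in
\eqref{eq:E}.

The filtered fibre at $s=0$ is computed by the equivariant cohomology for the
cocharacter determined by $(\nu,1)$. It does not involve $\varphi$.
\end{proof}

\subsection{The sign rule}

\begin{theorem}\label{thm:signs}
The $c$-form is nondegenerate on $F'_pJ_V$, and it is definite of sign $(-1)^p$
on $F'_pJ_V\cap(F'_{p-1}J_V)^\perp$.
\end{theorem}

\begin{proof}
\step{The geometric form.}
Extend the real pairings sesquilinearly. Since $E^+\cap E^-=0$, the pairing
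between $N(E^+)$ and $N(E^-)$ takes values in $\mathsf S$. Both modules are
generated in degree $d$, so on generators the pairing is a constant
sesquilinear form $b$ on $V_\mu$. This form is nondegenerate, by Verdier
duality and localization at the isolated fixed point. By
Theorem~\ref{thm:BF}, the self-pairing of $N(E^-)$ at a real point $(\xi,1)$ is
\begin{equation}\label{eq:geomform}
 (u,v)\longmapsto b(A(\xi)u,v).
\end{equation}
In particular, \eqref{eq:geomform} is Hermitian wherever it is defined.

Near $(\nu,1)$ the modules $N(E^>)$ and $N(E^-)$ agree. Hence the
complexification of the space $\mathsf J$ in Proposition~\ref{prop:HR} is
$V_\mu/\ker A(\nu)=J_V$, with the form \eqref{eq:geomform} at $\xi=\nu$. By
Proposition~\ref{prop:geometric-bundle}, $\mathsf F_{p+d/2}=F'_p$.
Proposition~\ref{prop:HR} therefore gives the assertion of the theorem for the
form
\[
 (-1)^{d/2}\,b(A(\nu)u,v).
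\]

\step{Positivity of $b$.}
Apply this with $\nu$ replaced by $k\varphi$, where $k$ is a large integer. Then
$E^>=E^+$, the operator $A(k\varphi)$ is invertible, and the filtration has its
only jump at $p=0$. So $(-1)^{d/2}b(A(k\varphi)\,\cdot\,,\cdot)$ is positive
definite. As $k\to\infty$, the operator $A(k\varphi)$ tends to the identity.
Thus $(-1)^{d/2}b$ is Hermitian and positive semidefinite. It is nondegenerate,
so it is positive definite. Write
\[
 (-1)^{d/2}b(u,v)=(Cu\mid v),
\]
with $C$ positive and self-adjoint.

\step{Comparison with the $c$-form.}
For real $\xi$, both $(A(\xi)u\mid v)$ and $(CA(\xi)u\mid v)$ are Hermitian.
Hence $C$ commutes with $A(\xi)$ for real $\xi$, and so for all $\xi$. It
follows that $C$ preserves $\cE_V$, the filtration $F'$, and $\ker A(\nu)$. The
eigenspaces of $C$ on $J_V$ split the filtration, and they are orthogonal for
both forms. On each eigenspace, the $c$-form \eqref{eq:cform} is a positive
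multiple of $(-1)^{d/2}b(A(\nu)\,\cdot\,,\cdot)$. This proves the theorem.
\end{proof}

\section{The Hodge filtration}\label{sec:hodge}

\subsection{Standard Hodge modules in families}

The flag variety of $\g_\C$ is $X\times X$, where $X=G/B$. Its $K$-orbits $Q_w$
are indexed by $w\in W$, and $Q_{w_0}$ is open. Let $j$ denote the inclusion of
an orbit. Twists are $\rho$-shifted, so that they are infinitesimal characters.
Put
\[
 \lambda_w(s)=\Bigl(\tfrac12(\mu+\nu(s)),\ \tfrac12w^{-1}(\mu-\nu(s))\Bigr).
\]
For $x\in\Q$, the orbit $Q_w$ carries a unique irreducible $K$-equivariant
local system $\gamma_x$ with twist $\lambda_w(x)$. Both $j_!\gamma_x$ and
$j_*\gamma_x$ underlie mixed Hodge modules.

The closure of $Q_w$ is a bundle of Schubert varieties over the second factor.
The extremal Pl\"ucker coordinate for the weight $\varphi/2$ spreads out to a
$K$-invariant section $f$ of a line bundle on this closure. The zero set of $f$
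is the boundary of $Q_w$, and $\gamma_x=f^x\gamma_0$.

We use three known facts.

\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=3em]
\item \emph{Standard modules} \cite{BB,BG,Vo}. Suppose that $\lambda_w(x)$ is
integrally dominant, meaning that it takes no negative integer value on a
positive coroot. Then $\Gamma(j_!\gamma_x)$ and $\Gamma(j_*\gamma_x)$ have the
same composition factors as $I(\mu,\nu(x))$. The first is cyclic and the second
is cocyclic.

\item \emph{Vanishing} \cite{DV3}. If $\mathcal N$ is a mixed Hodge module on
$X\times X$ with dominant twist, then $H^i(F_p\mathcal N)=0$ for all $i>0$ and
all $p$.

\item \emph{Families} \cite{Sa2,MP,DV3,DY}. Let $\cM=j_*(f^s\gamma_0[s])$, so
that $\cM/(s-x)\cM=j_*\gamma_x$. Away from the boundary of $Q_w$, filter $\cM$
by the order of normal derivatives plus the degree in $s$. Give $\cM$ the
direct image of this filtration. The Kashiwara--Malgrange filtration along $f$
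provides $K$-equivariant $\mathcal D[s]$-submodules
\[
 \cV_x\subset\cV_x^+\subset\cM\qquad(x\in\Q),
\]
usually written $V^{>-x}$ and $V^{-x}$. They increase with $x$, jump on a
discrete set, and exhaust $\cM$. One has $\cV_y=\cV_x$ for $y$ slightly less
than $x$, and $\cV_y=\cV_x^+$ for $y$ slightly greater than $x$. A power of
$s-x$ kills $\cV_x^+/\cV_x$. The induced filtrations are coherent and bounded
below, and there are exact sequences
\begin{gather*}
 0\longrightarrow F_{p-1}\cV_x\xrightarrow{\ s-x\ }F_p\cV_x
 \longrightarrow F_p(j_!\gamma_x)\longrightarrow0,\\
 0\longrightarrow F_{p-1}\cV_x^+\xrightarrow{\ s-x\ }F_p\cV_x^+
 \longrightarrow F_p(j_*\gamma_x)\longrightarrow0.
\end{gather*}
\end{enumerate}

Morphisms of mixed Hodge modules are strict. So (H2) says that $\Gamma$ is
filtered exact at a dominant twist. In particular:
\begin{equation}\label{eq:subquotient}
 \parbox{0.82\textwidth}{an irreducible constituent of multiplicity one in
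 $\Gamma(\mathcal N)$ inherits from $\Gamma(F_\bullet\mathcal N)$ its own Hodge
 filtration, up to a shift.}
\end{equation}

For $x\ge0$, let $w(x)$ be the unique element $w$ such that $\lambda_w(y)$ is
dominant for all $y$ slightly greater than $x$. Then $\lambda_{w(x)}(x)$ is
dominant. The function $w(x)$ changes only at the finitely many points $x>0$
where $\mu-\nu(x)$ is singular, and it equals $w_0$ for large $x$.

By Proposition~\ref{prop:geometric-bundle} we are free to choose $\varphi$.
Consider the finitely many pairs $(\beta,x)$, with $\beta\in R^+$, for which
\begin{equation}\label{eq:special}
 x<0\ \text{ and }\ \nu(x)_\beta\in D_\beta,
 \qquad\text{or}\qquad
 x>0\ \text{ and }\ \nu(x)_\beta=\mu_\beta .
\end{equation}
We choose $\varphi$ so that, for each such pair,
\begin{equation}\label{eq:generic}
 \nu(x)_\alpha\notin\Z\qquad\text{for all }\alpha\in R^+\setminus\{\beta\}.
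\end{equation}
This is possible. If $\nu(x)_\beta=c$, then
$\nu(x)_\alpha=\nu_\alpha+(c-\nu_\beta)\varphi_\alpha/\varphi_\beta$, and
$c\ne\nu_\beta$. The excluded directions therefore form a locally finite union
of hyperplanes in the open dominant cone.

\subsection{The Hodge bundles}

Let $w$ be a value of the function $w(\cdot)$, and let $x\ge0$ be a rational
number with $\lambda_w(x)$ dominant. By (H2), (H3) and induction on $p$, the
sheaves $F_p\cV_x$ have no higher cohomology. Consider the graded
$\C[\sigma,\hbar]$-module
\[
 \bigoplus_p\Gamma(F_p\cV_x)_V .
\]
The element $\sigma-x\hbar$ acts injectively on it. The quotient is the Rees
module of the filtered space $\Gamma(j_!\gamma_x)_V$, which is finite free over
$\C[\hbar]$. Hence the module is finite free. It defines a vector bundle
$\cH_{w,x,V}$ on $\PP^1$, whose filtered fibre at $x$ is
$\Gamma(j_!\gamma_x)_V$ with its Hodge filtration.

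In the same way, $\cV_x^+$ defines a bundle $\cH^+_{w,x,V}$ with filtered fibre
$\Gamma(j_*\gamma_x)_V$ at $x$. All these bundles have generic fibre
$\Gamma(\cM)_V\otimes_{\C[s]}\C(s)$.

\begin{lemma}\label{lem:generic}
The $(\g_\C,K)$-module $\Gamma(\cM)\otimes_{\C[s]}\C(s)$ is isomorphic to
$\mathbf I$.
\end{lemma}

\begin{proof}
There are infinitely many rational $y\ge0$ for which $\lambda_w(y)$ is dominant
and $I(\mu,\nu(y))$ is irreducible. By (H1), the fibre of the Hodge family at
such a point is $\bar I(\mu,\nu(y))$. So the two modules over $\C(s)$ have the
same $K$-multiplicities. Moreover, $U(\g_\C)^K$ acts on their minimal $K$-types
by the same character, because the two characters agree at infinitely many
points. The module $\mathbf I$ is irreducible by (P). An irreducible module is
determined by the action of $U(\g_\C)^K$ on any one of its $K$-types. Hence
$\mathbf I$ is a subquotient of the other module, and equality of
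multiplicities gives the isomorphism.
\end{proof}

For the minimal $K$-type, each Hodge bundle is a line bundle. Shift the
filtration so that this line bundle has degree zero. Then choose the
isomorphism of Lemma~\ref{lem:generic} so that its generating section
corresponds to a constant vector. We make these two normalizations from now on,
separately for $\cH_{w,x}$ and for $\cH^+_{w,x}$.

The Lie algebra $\g_\C$ maps $F_p$ to $F_{p+1}$. Therefore, as $V$ varies, the
stalks of a Hodge bundle at any point of $\PP^1$ form a normalized lattice in
$\mathbf I$.

\begin{lemma}[Inclusion]\label{lem:inclusion}
With $w=w(0)$, one has $\cE_V\subset\cH_{w,0,V}$ for every $V$.
\end{lemma}

\begin{proof}
We compare stalks. By Lemma~\ref{lem:extremal}(1), there is nothing to prove at
a point where the lattice defining $\cE$ has cyclic fibre. This covers the ray
$[0,\infty)$ by (P), and the point $\infty$ by Lemma~\ref{lem:extremal}(3). By
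(P), it also covers every other point $x$, unless $\nu(x)_\beta\in D_\beta$ for
some $\beta\in R^+$. Such an exceptional $x$ is a negative rational number, and
\eqref{eq:generic} applies to it.

We claim that $\lambda_w(x)$ is integrally dominant at an exceptional point. By
\eqref{eq:generic}, only $\beta$ needs to be checked. Since $x<0$,
\[
 \nu_\beta>\nu(x)_\beta>|\mu_\beta|.
\]
Thus $(\mu+\nu(x))_\beta$ and $(\mu-\nu(x))_\beta$ are nonzero, and have the
same signs as at $x=0$. The twist $\lambda_w(0)$ is dominant, so the claim
follows.

By (H3), the quotient $\cM/\cV_0$ is supported over $[0,\infty)$. The stalk of
$\cH_{w,0}$ at $x$ is therefore the localization of $\Gamma(\cM)$ at $x$. Its
fibre embeds in $\Gamma(j_*\gamma_x)$, which is cocyclic by (H1). By
Lemma~\ref{lem:extremal}(2), this stalk contains $\bar L_x$.
\end{proof}

\begin{lemma}[Degree]\label{lem:degree}
With $w=w(0)$, one has $h(\cH_{w,0,V})=h(\cE_V)$ for every $V$.
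\end{lemma}

\begin{proof}
Fix $V$, and put $\mathsf h(w,x)=h(\cH_{w,x,V})$. This integer is the sum of
the jumps of the Hodge filtration on $\Gamma(j_!\gamma_x)_V$, indexed so that
the minimal $K$-type first appears in $F_0$. We follow it along the ray.

\step{Step 1: moving within one orbit.}
Consider rational points at which $\lambda_w$ is dominant. By (H3),
$\mathsf h(w,y)=\mathsf h(w,x)$ for $y$ slightly less than $x$. Also
$\mathsf h(w,y)=h(\cH^+_{w,x,V})$ for $y$ slightly greater than $x$.

The filtrations on $\cV_x$ and $\cV_x^+$ are induced from $\cM$, and a power of
$s-x$ kills their quotient. So the two associated bundles agree on
$\PP^1\setminus\{x\}$. This remains true after normalization, since the two
normalizations differ by a twist by a multiple of the divisor $x$.

At $x$ itself, the fibres are $\Gamma(j_!\gamma_x)$ and $\Gamma(j_*\gamma_x)$.
By (H1) they are cyclic and cocyclic. By Lemma~\ref{lem:extremal}, the two
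stalks are then $L_x$ and $\bar L_x$. Consequently
\[
 \mathsf h(w,x)-h(\cH^+_{w,x,V})=\ord_{s=x}\det A(\nu(s)).
\]

\step{Step 2: changing the orbit.}
Suppose that $w(\cdot)$ changes from $w'$ to $w''$ at $x>0$. Both
$\lambda_{w'}(x)$ and $\lambda_{w''}(x)$ are dominant, and
$\nu(x)_\beta=\mu_\beta$ for some $\beta\in R^+$. By \eqref{eq:generic} and
(P), the module $I(\mu,\nu(x))$ is irreducible. Both standard Hodge modules
thus have $J(\mu,\nu(x))$ as their global sections. By \eqref{eq:subquotient},
each induces the Hodge filtration of this irreducible module. Hence
$\mathsf h(w',x)=\mathsf h(w'',x)$.

\step{Step 3: large $x$.}
For large $x$ the orbit is open. Then
$\Gamma(\cM)=\Gamma(Q_{w_0},\gamma_0)\otimes\C[s]$, filtered by the degree in
$s$. The submodules $\cV_x$ exhaust $\cM$. So, for $x$ large enough, $\cV_x$
contains all the constant sections of type $V$ and of the minimal $K$-type.
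Both corresponding bundles are then trivial, and $\mathsf h(w_0,x)=0$.

\step{Step 4: summation.}
Only finitely many jumps occur before such an $x$ is reached. Adding them gives
\[
 \mathsf h(w(0),0)=\sum_{x\ge0}\ord_{s=x}\det A(\nu(s)).
\]
By \eqref{eq:hE}, the right-hand side is $h(\cE_V)$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}
\step{Step 1: the standard module.}
Choose $\varphi$ satisfying \eqref{eq:generic}, and put $w=w(0)$. By
Lemmas~\ref{lem:inclusion} and~\ref{lem:degree}, the inclusion
$\cE_V\subset\cH_{w,0,V}$ has colength zero. So it is an equality for every
$V$. Taking fibres at $s=0$ gives an isomorphism of filtered modules
\[
 \bigl(I(\mu,\nu),F'\bigr)\simeq\bigl(\Gamma(j_!\gamma_0),F\bigr).
\]

\step{Step 2: the irreducible quotient.}
The module $I(\mu,\nu)$ is cyclic, and $J$ occurs in it once, as its
irreducible quotient. By \eqref{eq:subquotient}, the image filtration on $J$ is
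the Hodge filtration up to a shift. The minimal $K$-type first appears in index
zero for both, so
\[
 F_pJ=F'_pJ\qquad\text{for all }p.
\]
By Proposition~\ref{prop:geometric-bundle}, $F'$ is the same for every strictly
dominant $\varphi$. The description of $F'$ after \eqref{eq:hE} now gives (b).

\step{Step 3: the signs.}
The filtration is $K$-stable, and distinct isotypic components are orthogonal
for the $c$-form. Part (a) therefore follows from Theorem~\ref{thm:signs},
applied to each $V$.
\end{proof}

\section{Rationality and other real groups}\label{sec:scope}

The rationality of $\nu$ is used in an essential way in
Proposition~\ref{prop:HR}. The element $(\nu,1)$ has to generate an algebraic
one-parameter subgroup, so that the quotient $Z$ exists. Passing to a limit of
rational parameters preserves inequalities only in their weak form. We have not
proved the strict inequalities at irrational real parameters.

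The assumption that $G$ is complex is used above all in Theorem~\ref{thm:BF}.
For another real group, the same method would require a slice whose
intersection form realizes the Knapp--Stein operator on each $K$-type.
Proposition~\ref{prop:HR} would apply to such a slice, provided that its
cohomology is of Tate type. We do not construct one, and the conjecture for
general real groups is not settled here.

\appendix
\section{The \texorpdfstring{$A_1$ and $A_2$}{A1 and A2} models}\label{app:models}

\subsection{Rank one}

Let $G=\mathrm{SL}_2(\C)$ and $\mu=m\ge0$, and let $V$ have highest weight
$n=m+2k$. The slice $Y$ is rationally smooth of dimension $2k$. The varieties
$Y\cap E^\pm$ are affine spaces with weights $\pm\xi-j\hbar$, for
$j=m+2,m+4,\dots,n$. In suitable bases, the maps $N(0)\to N(E^\pm)$ are
multiplication by the corresponding Euler classes. Their ratio is
\[
 \prod_j\frac{\xi-j\hbar}{-\xi-j\hbar}
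 =(-1)^k\prod_j\frac{\xi-j\hbar}{\xi+j\hbar}.
\]
This is $A(\xi/\hbar)$, up to the constant $(-1)^k$, as
Theorem~\ref{thm:BF} asserts.

Suppose that $\nu\ge-m$ is not a point of reducibility. Part (b) of the Main
Theorem places $V$ in Hodge level
\[
 p=\#\{j=m+2,m+4,\dots,n:\ j>\nu\}.
\]
This is also the number of negative factors in $A(\nu)$, which confirms
part~(a). For $|\nu|<m$ one gets $p=k$. This is the order of normal derivatives
along the closed orbit, as it should be.

\subsection{Rank two}

Let $G=\mathrm{SL}_3(\C)$ and $\mu=0$, and let $V$ be the adjoint
representation. Let $\alpha_1,\alpha_2$ be the simple roots and $\theta$ their
sum. On $V_0=\mathfrak t$,
\[
 A_\beta(t)^{-1}=1+\frac4{t-2}\,\pi_\beta ,
\]
where $\pi_\beta$ is the orthogonal projection onto the line of $\beta^\vee$.

Suppose that $0<\nu_{\alpha_1}<2<\nu_{\alpha_2}$. The operator $A(\nu(s))$
degenerates at only one point of the ray, namely where $\nu(s)_{\alpha_1}=2$.
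Part (b) gives $F_0J_V=\ker\pi_{\alpha_1}$ and $F_1J_V=\mathfrak t$.

On the image of $A(\nu)$, the $c$-form is $(A(\nu)^{-1}u\mid u)$. For a unit
vector $u\in\ker\pi_{\alpha_1}$, its value is
\[
 1+\tfrac34(\kappa_{\alpha_2}+\kappa_\theta)
  +\tfrac38\kappa_{\alpha_2}\kappa_\theta>0,
 \qquad\text{where }\kappa_\beta=\frac4{\nu_\beta-2}.
\]
Since $\det A(\nu)<0$, the form is negative on the orthogonal complement of
this line. Here the signature alone shows that some line is positive. The
theorem shows that the Hodge line is such a line.

\end{document}
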